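# Ideal magnetohydrodynamics with a physical vacuum boundary: local well-posedness and a sharp threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove local existence and uniqueness of smooth solutions to the three-dimensional ideal compressible MHD equations for a gas whose density vanishes on a free boundary at the physical vacuum rate. The domain and the adiabatic exponent are arbitrary, and no symmetry, smallness or compatibility condition is imposed. For smooth data with bounded entropy the result is sharp: the problem is well posed if and only if the ratio of magnetic pressure to gas pressure vanishes on the boundary. The obstruction is magnetic buoyancy. Stronger fields are allowed if the gas is stably stratified in the sense of Newcomb.

## 1. Introduction

### 1.1. The problem and earlier results

A perfectly conducting ideal gas with adiabatic exponent $\gamma>1$ obeys

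$$
\begin{aligned}
&D_t\rho+\rho\operatorname{div}u=0,\qquad D_tp+\gamma p\operatorname{div}u=0,\\
&\rho D_tu+\nabla\big(p+\tfrac12|B|^2\big)=B\cdot\nabla B,\\
&D_tB=B\cdot\nabla u-B\operatorname{div}u,\qquad \operatorname{div}B=0,
\end{aligned}\tag{1.1}
$$

where $D_t=\partial_t+u\cdot\nabla$. The gas occupies a bounded domain that moves with it. There is no exterior field, so $p+\frac12|B|^2=0$ on the boundary. The boundary is a *physical vacuum* if $\rho=0$ there and the squared sound speed $\gamma p/\rho$ is comparable to the distance to the boundary.

For $B=0$, local well-posedness was proved by Coutand–Shkoller [2] and Jang–Masmoudi [7]. Low-regularity theories are due to Ifrim–Tataru [6] and, with variable entropy, Liu–Luo [11]. These proofs use the transport of vorticity, which the Lorentz force destroys.

For $B\ne0$, the multidimensional free boundary theory of (1.1) assumes that the density is bounded below.

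- Secchi–Trakhinin [15] treated an exterior field that is not collinear with $B$.
- Trakhinin–Wang treated zero exterior field under the Taylor sign condition [17], and with surface tension [18].
- Lindblad–Zhang [10] proved a priori estimates without loss of anisotropic regularity.

See [16] for a recent account. Trakhinin and Wang [17, §1] state the extension to gases, with $\rho=0$ on the boundary, as an open problem. To our knowledge it has remained open. We solve it for smooth physical vacuum data.

### 1.2. Results

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary $\Gamma$. Let $w\in C^\infty(\overline\Omega)$ be positive in $\Omega$, with $w=0$ and $\nabla w\neq0$ on $\Gamma$. The initial data are a velocity $u_0$ and

$$
\rho_0=w^\alpha,\qquad p_0=Kw^{\alpha+1},\qquad B_0=w^{\alpha/2+\theta}\beta,\qquad \operatorname{div}B_0=0. \tag{1.2}
$$

Here $u_0,K,\beta\in C^\infty(\overline\Omega)$, $\min K>0$, $\alpha>0$, and $\theta\in\{\frac12,1,\frac32,\dots\}$. The entropy $\log(p_0/\rho_0^\gamma)$ is bounded exactly when $\gamma$ equals

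$$\gamma_*:=1+1/\alpha .$$

This is the standard case, and it includes isentropic gases.

The condition on $\theta$ makes the magnetic stress per unit mass smooth up to $\Gamma$. Nothing is lost by omitting $\theta=0$. In that case the Lorentz acceleration is $-\frac{\alpha}{2w}|\beta|^2\nabla w+O(1)$, which is bounded only if $\beta|_\Gamma=0$, and then one may take $\theta=1$. Examples of (1.2) are $B_0=\operatorname{curl}(w^{\alpha/2+\theta+1}A)$ with any smooth vector field $A$.

Write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the inner product and norm of $\mathcal H=L^2(\Omega,w^\alpha dy)$. A star denotes the formal adjoint in $\mathcal H$. Put

$$Y=\beta\cdot\nabla,\qquad X=w^\theta Y .$$

The constraint $\operatorname{div}B_0=0$ reads $(\frac\alpha2+\theta)Yw=-w\operatorname{div}\beta$. Hence $Y$ is tangent to $\Gamma$, and

$$
X^*(w^\theta f)=-w^{2\theta}(Y-\operatorname{div}\beta)f. \tag{1.3}
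$$

Let $x=\eta(t,y)$ be the flow map, and set $F=D\eta$, $J=\det F$, $\nabla_x=F^{-T}\nabla$. Along particle paths,

$$\rho=\rho_0/J,\qquad p=p_0J^{-\gamma},\qquad B=w^{\alpha/2}b,\qquad b:=J^{-1}X\eta .$$

Writing the total pressure as $q=w^{\alpha+1}Q$, the free boundary problem becomes

$$
\eta_{tt}+w^{-\alpha}J\nabla_xq+X^*b=0,\qquad Q=KJ^{-\gamma}+\frac{|b|^2}{2w},\qquad (\eta,\eta_t)|_{t=0}=(\mathrm{id},u_0). \tag{1.4}
$$

A *smooth solution* is a solution $\eta\in C^\infty([0,T]\times\overline\Omega)$ with $J>0$. We define $C^2$ solutions in the same way. For short times $\eta(t)$ is a diffeomorphism, and it gives a solution of (1.1) with a physical vacuum boundary.

We call the problem **well posed** at the given data if there is $T>0$ with the following two properties.

**(W1)** There is exactly one smooth solution $\eta$ on $[0,T]$.

**(W2)** Suppose $u_0^n\to u_0$ in $C^\infty(\overline\Omega)$. Then for large $n$ there is a smooth solution $\eta^n$ on $[0,T]$ with initial velocity $u_0^n$. For every $k$ and every $\vartheta\in(0,1)$ there is $C$, independent of $n$, such that
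$$\|\eta^n-\eta\|_{C^k([0,T]\times\overline\Omega)}\le C\|u_0^n-u_0\|_{C^0}^{\vartheta}.$$

Define

$$\mathcal N_0=\gamma K-\gamma_*\big(K+\tfrac12w^{2\theta-1}|\beta|^2\big).$$

**Theorem 1.** *The problem is well posed in each of the following cases:*

*(a) $\gamma=\gamma_*$ and $\theta\ge1$;*

*(b) $\mathcal N_0>0$ on $\Gamma$.*

**Theorem 2.** *Let $\theta=\frac12$, and suppose that $\beta\ne0$ and $\mathcal N_0<0$ at some point of $\Gamma$. Let $\eta$ be a smooth solution. Then there are fields $v_n\in C_c^\infty(\Omega)$ with $v_n\to0$ in $C^\infty(\overline\Omega)$, times $T_n\to0$, and numbers $m_n$ such that*

$$m_n/\|v_n\|_{C^k}^{\vartheta}\to\infty\qquad\text{for every }k\text{ and every }\vartheta>\tfrac12,$$

*and every $C^2$ solution $\tilde\eta$ on $[0,T_n]$ with initial velocity $u_0+v_n$ satisfies $\|\tilde\eta-\eta\|_{C^2([0,T_n]\times\overline\Omega)}\ge m_n$.*

**Corollary 3.** *For data (1.2) with bounded entropy, the problem is well posed if and only if $|B_0|^2/p_0=0$ on $\Gamma$.*

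*Proof.* We have $|B_0|^2/p_0=w^{2\theta-1}|\beta|^2/K$. If this vanishes on $\Gamma$, then either $\theta\ge1$, or $\beta/w$ is smooth and $\theta$ can be increased by one. Theorem 1(a) applies. Otherwise $\theta=\frac12$ and $\mathcal N_0=-\frac\gamma2|\beta|^2<0$ somewhere on $\Gamma$. Then either no smooth solution exists, or (W2) fails by Theorem 2. ∎

The inequality $\mathcal N_0>0$ is the boundary limit of Newcomb's criterion $|\nabla\rho|/\rho>|\nabla q|/(\gamma p)$ for a static plane atmosphere [13]. Its violation causes the Parker instability [14]. Here the acceleration of the boundary plays the role of gravity, and the growth rate at depth $w$ is of order $w^{-1/2}$.

We work in $C^\infty$ throughout and make no claim about optimal finite regularity.

### 1.3. Method

The starting point is the idea used for incompressible MHD by Gu, Luo and Zhang [3], following Gu–Wang [4]. In Lagrangian coordinates the frozen-in field is a fixed tangential derivative of the flow map, and this derivative can be estimated on the same footing as $\partial_t$. As in [3], solutions are constructed through a tangential $\kappa$-regularization with estimates uniform in $\kappa$.

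Here this idea lets us write the linearized force as $\mathcal D^*\mathbb A\mathcal D$, up to a bounded term. The operator $\mathcal D$ is built from $X$ and a weighted divergence, and it depends neither on time nor on the solution. We commute it with a weighted version of Lindblad's modified Lie derivatives [9].

The second ingredient replaces the vorticity estimates. We keep the total pressure as an independent unknown. By (1.3), the magnetic tension then carries a factor $w$, and normal regularity follows from ordinary differential equations. Only two normal derivatives enter the Nash–Moser argument. The others are recovered afterwards from the nonlinear equation.

Nash–Moser iteration was applied to spherically symmetric physical vacuum problems by Makino [12]. Measuring ill-posedness by the failure of Hölder continuity follows [8].

## 2. Conormal spaces

Let $Z_0=\partial_t$, and let $Z_1,\dots,Z_6$ be the fields $w\partial_{y_i}$ and $w_{y_i}\partial_{y_j}-w_{y_j}\partial_{y_i}$. These six fields generate all smooth vector fields tangent to $\Gamma$. For a word $I$, let $Z^I$ be the corresponding product.

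Let $\mathcal A^0$ be the space of smooth functions on $[0,T]\times\Omega$ for which all the norms

$$|f|_s=\max_{|I|\le s}\|Z^If\|_{L^\infty}$$

are finite. With the induced gradings, define

$$\mathcal A^m=\{f:\partial_y^\mu f\in\mathcal A^0\text{ for }|\mu|\le m\}\quad(m\in\mathbb N),\qquad \mathcal A^\nu=w^\nu\mathcal A^0\quad(\nu<0).$$

We use the same notation for vector-valued functions. Note that $\sqrt w\in\mathcal A^0$ and $\bigcap_m\mathcal A^m=C^\infty([0,T]\times\overline\Omega)$. A subscript $\flat$ denotes the subspace of *flat* functions, those that vanish to infinite order at $t=0$.

Near $\Gamma$ we use finitely many collar charts $(\sigma_1,\sigma_2,w)$, $0<w<w_0$, and write $\partial_a=\partial_{\sigma_a}$ for $a=1,2$. Away from $\Gamma$ all the spaces $\mathcal A^\nu$ coincide.

In the variables $(t,\sigma,\log w)$, the norm $|\cdot|_s$ is the usual $C^s_b$ norm. The usual interpolation, product and composition inequalities therefore hold. In particular, products and compositions with smooth functions are smooth tame maps on $\mathcal A^m$, in the sense of Hamilton [5].

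Put $\nu^+=\min(\nu+\frac12,0)$ for $\nu<0$, and $\nu^+=\nu+1$ for integers $\nu\ge0$. Put also

$$\Lambda=w\partial_w+\alpha+1,\qquad \nu_0=-1-\alpha/2 .$$

**Lemma 4.** *The following hold in a collar chart, with tame estimates. Here $m\ge\max(\nu,0)$ is an integer.*

1. *$Z_j\mathcal A^\nu\subset\mathcal A^\nu$, $\ \mathcal A^m\mathcal A^\nu\subset\mathcal A^\nu$, and $w\mathcal A^\nu\subset\mathcal A^{\nu^+}$.*
2. *If $f,\partial_wf\in\mathcal A^\nu$, then $f\in\mathcal A^{\nu^+}$.*
3. *If $f\in\mathcal A^{\nu_0}$ and $\Lambda f\in\mathcal A^\nu$ with $\nu\ge\nu_0$, then $f\in\mathcal A^\nu$.*
4. *If $f_{tt}+M_1f_t+M_0f\in\mathcal A^\nu$ with matrices $M_i\in\mathcal A^m$, and the Cauchy data of $f$ are smooth up to $\Gamma$, then $f\in\mathcal A^\nu$.*

*Proof.* Part 1 follows from Leibniz' rule, since $w\partial_{y_i}$ is one of the $Z_j$.

Part 2 follows from the definition when $\nu\ge0$. When $\nu<0$, integrate $\partial_wf$ from $w_0$ and use $\int_w^{w_0}s^\nu ds\le Cw^{\nu^+}$. Derivatives containing a factor $w\partial_w$ are covered by part 1.

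In part 3 we have $w^{\alpha+1}f\to0$ as $w\to0$, because $\nu_0>-\alpha-1$. Hence

$$f(w)=\int_0^1s^\alpha(\Lambda f)(sw)\,ds,$$

and this integral operator is bounded in each norm of $\mathcal A^\nu$.

For part 4, differentiate the equation for the fundamental matrix. The product inequality and Gronwall's lemma show that this matrix and its inverse lie in $\mathcal A^m$, with tame bounds. Now use Duhamel's formula. ∎

**Lemma 5.** *The spaces $\mathcal A^m_\flat$, $m\ge0$, are tame Fréchet spaces.*

*Proof.* Finite products and tame direct summands of tame spaces are tame. The space $C_b^\infty(\mathbb R^{1+n})$ is tame by the Littlewood–Paley decomposition. The flat $C_b^\infty$ functions on $[0,T]\times\mathbb R^n$ form a tame direct summand of it. To see this, use Seeley extension across $t=T$ and the projection $f\mapsto f-E(f|_{t\le0})$, where $E$ is Seeley extension across $t=0$.

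Now take a partition of unity. Send each boundary piece $f$ to $\partial_w^mf$, regarded as a function of $(t,\sigma,\log w)$, together with the traces $\partial_w^jf|_{w=0}$ for $j<m$. Taylor's formula, followed by a cutoff, is a tame left inverse of this map. ∎

We use the Nash–Moser theorem in the following form [5, Theorems II.3.1.1 and III.1.1.1].

> Let $\Psi$ be a smooth tame map from an open subset of a tame space to a tame space. Suppose that $\Psi'(U)$ is bijective for every $U$, and that $(U,f)\mapsto\Psi'(U)^{-1}f$ is continuous and tame. Then $\Psi$ is locally invertible, with smooth tame local inverses.

Continuity of the family of inverses follows from locally uniform tame estimates and the resolvent identity.

## 3. The linearized problem

In Sections 3–6 we assume (a) or (b). We treat $U=(\eta,Q)\in\mathcal A^2\times\mathcal A^2$ as a pair of independent unknowns, and define

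$$q=w^{\alpha+1}Q,\qquad G=w^{-\alpha}J\nabla_xq,\qquad P=Q-\frac{|b|^2}{2w},\qquad \mathcal N=\gamma P-\gamma_*Q .$$

Call $U$ *admissible* if $\inf J>0$, $\inf P>0$ and, in case (b), $\mathcal N>0$ on $[0,T]\times\Gamma$. These conditions are open. The equations in (1.4) say that $\Phi(U)=0$, where

$$\Phi(U)=\big(\eta_{tt}+G+X^*b,\ \ J^\gamma P-K\big).$$

In a collar chart, let $j=\det\partial y/\partial(\sigma_1,\sigma_2,w)$. Then

$$
\begin{gathered}
G=N\Lambda Q+wN^1\partial_1Q+wN^2\partial_2Q,\\
jN=\partial_1\eta\times\partial_2\eta,\qquad jN^1=\partial_2\eta\times\partial_w\eta,\qquad jN^2=\partial_w\eta\times\partial_1\eta .
\end{gathered}\tag{3.1}
$$

The chain rule gives

$$
G\cdot\partial_a\eta=wJ\partial_aQ,\qquad G\cdot\partial_w\eta=J\Lambda Q. \tag{3.2}
$$

In $G$, the derivative $\partial_w$ occurs only as $w\partial_w$, so $G\in\mathcal A^2$. By (1.3), $X^*b\in w\mathcal A^1\subset\mathcal A^2$. Thus $\Phi$ is a smooth tame map into $\mathcal A^2\times\mathcal A^1$.

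On $\Gamma$ we have $G=(\alpha+1)QN$. After decreasing $w_0$, locally uniformly in $U$, it follows that

$$
|\det(\partial_1\eta,\partial_2\eta,G)|\ge c>0\quad\text{in the collar charts}. \tag{3.3}
$$

**Proposition 6.** *For admissible $U$, the map $\Phi'(U):\mathcal A^2_\flat\times\mathcal A^2_\flat\to\mathcal A^2_\flat\times\mathcal A^1_\flat$ is bijective. Its inverse satisfies tame estimates, locally uniformly in $U$.*

The proof occupies the rest of this section and the next two. We do not assume that $\Phi(U)=0$.

Let $(\xi,R)$ be a variation of $(\eta,Q)$, and denote other variations by a dot. With $d=\operatorname{div}_x\xi$,

$$\dot J=Jd,\qquad \dot b=J^{-1}X\xi-bd=w^\theta J^{-1}(Y\xi-d\,Y\eta).$$

The equation $\Phi'(U)(\xi,R)=(f_1,f_2)$ reads

$$
\xi_{tt}+\dot G+X^*\dot b=f_1, \tag{3.4}
$$

$$
R=-\gamma Pd+\frac{b\cdot\dot b}{w}+J^{-\gamma}f_2
=-\Big(\gamma P+\frac{|b|^2}{w}\Big)d+w^{2\theta-1}J^{-2}\,Y\eta\cdot Y\xi+J^{-\gamma}f_2. \tag{3.5}
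$$

Eliminating $R$ defines a spatial operator $L$ and gives

$$
\xi_{tt}+L\xi=f_1-w^{-\alpha}J\nabla_x(w^{\alpha+1}J^{-\gamma}f_2)\in\mathcal A^0_\flat . \tag{3.6}
$$

### The quadratic form of $L$

We have

$$w^\alpha\dot G=J\big[\nabla_x(w^{\alpha+1}R)+d\,\nabla_xq-(\nabla_x\xi^i)\partial_{x_i}q\big].$$

Take $f_2=0$ and pair with $\xi'\in C_c^\infty(\Omega)$. Use the identity

$$(\xi'\cdot\nabla_x\xi^i)\partial_{x_i}q=\xi'\cdot\nabla_x(\xi\cdot\nabla_xq)-\nabla_x^2q(\xi,\xi'),$$

and integrate by parts with respect to $J\,dy$. Since $X\xi'=J(\dot b'+bd')$, the two terms containing $(b\cdot\dot b)\,d'$ cancel. The result is

$$
\langle L\xi,\xi'\rangle=\int\Big[w^\alpha(\gamma wP\,dd'+\dot b\cdot\dot b')+d\,\xi'\cdot\nabla_xq+d'\,\xi\cdot\nabla_xq+\nabla_x^2q(\xi,\xi')\Big]J\,dy .
$$

In particular $L$ is formally symmetric. This is a version of the energy principle of [1].

Introduce

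$$\xi=S\zeta,\qquad S=J^{-1}F,\qquad \delta\zeta=w^{-\alpha}\operatorname{div}(w^\alpha\zeta).$$

Piola's identity gives $Jd=\operatorname{div}\zeta$. Also $J\,\xi\cdot\nabla_xw=\zeta\cdot\nabla w$. Set

$$\mathsf d=\sqrt w\,d,\qquad \mathsf n=J^{-1}w^{-1/2}\zeta\cdot\nabla w,\qquad \mathsf e=\mathsf d+\alpha\mathsf n=J^{-1}\sqrt w\,\delta\zeta .$$

Inserting $q=w^{\alpha+1}Q$, we find $\langle L\xi,\xi\rangle=\int\mathfrak q\,Jw^\alpha dy$, where

$$
\begin{aligned}
\mathfrak q={}&\gamma P\mathsf d^2+2(\alpha+1)Q\,\mathsf d\mathsf n+\alpha(\alpha+1)Q\,\mathsf n^2\\
&+|J^{-1}X\xi-w^{-1/2}b\,\mathsf d|^2+2\sqrt w\,\mathsf d\;\xi\cdot\nabla_xQ+\mathsf H(\xi,\xi)
\end{aligned}\tag{3.7}
$$

and

$$\mathsf H=(\alpha+1)\big(Q\nabla_x^2w+\nabla_xw\otimes\nabla_xQ+\nabla_xQ\otimes\nabla_xw\big)+w\nabla_x^2Q\in\mathcal A^0 .$$

This calculation uses neither (a) nor (b). The first line of (3.7) equals

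$$
\gamma_*Q\,\mathsf e^2+\mathcal N\mathsf d^2. \tag{3.8}
$$

Define an operator that is independent of $t$ and $U$:

$$
\mathcal D\zeta=\begin{cases}(\zeta,\ X\zeta,\ \sqrt w\,\delta\zeta)&\text{in case (a)},\\[2pt]
(\zeta,\ X\zeta,\ \sqrt w\,\delta\zeta,\ w^{-1/2}\zeta\cdot\nabla w)&\text{in case (b)}.\end{cases}
$$

**Lemma 7.** *There are a constant $C_0$ and a symmetric, uniformly positive matrix $\mathbb A\in\mathcal A^0$ such that $S^TLS=\mathcal D^*\mathbb A\mathcal D-C_0$. Locally in $U$, the constant $C_0$ and the lower bound for $\mathbb A$ are fixed, and $\mathbb A$ is a tame function of $U$.*

*Proof.* It suffices to express $\mathfrak q$ as a quadratic form in the entries of $\mathcal D\zeta$, with coefficients in $\mathcal A^0$, that is uniformly positive when the first entry is set to zero. Adding $C_0|\zeta|^2$ to $J\mathfrak q$ then makes the whole form positive. Note that $X\xi=SX\zeta+(XS)\zeta$.

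In case (a), $b\in w\mathcal A^0$ and $\mathcal N=-\gamma|b|^2/(2w)\in w\mathcal A^0$. So, after using (3.8), $\mathsf d$ occurs only through

$$\sqrt w\,\mathsf d=\sqrt w\,\mathsf e-\alpha J^{-1}\zeta\cdot\nabla w .$$

Make this substitution and set the first entry to zero. What remains is

$$
\gamma P\mathsf e^2+|J^{-1}SX\zeta-w^{-1/2}b\,\mathsf e|^2, \tag{3.9}
$$

which is uniformly positive.

In case (b), substitute $\mathsf d=\mathsf e-\alpha\mathsf n$ and set the first entry to zero. By (3.8), the resulting form is uniformly positive near $\Gamma$. Everywhere in $\Omega$ it reduces to (3.9) when $\mathsf n=0$. To obtain positivity away from $\Gamma$, add to $\mathfrak q$ a large multiple of $w\mathsf n^2-J^{-2}(\zeta\cdot\nabla w)^2$, which vanishes for every vector field $\zeta$. ∎

Multiplying (3.6) by $S^T$ now gives

$$
g\zeta_{tt}+g_1\zeta_t+g_0\zeta+\mathcal D^*\mathbb A\mathcal D\zeta=f\in\mathcal A^0_\flat . \tag{3.10}
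$$

Here $g=S^TS$ is uniformly positive, and $\mathbf a=(g,g_1,g_0,\mathbb A)\in\mathcal A^0$ is a tame function of $U$.

## 4. Conormal estimates

**Lemma 8.** *Equation (3.10) has a flat solution with $\zeta,\operatorname{div}\zeta\in\mathcal A^{\nu_0}$, satisfying tame estimates in terms of $(\mathbf a,f)$. It has at most one solution in $\mathcal A^1_\flat$.*

*Proof.* **Step 1: regularization.** For $0\le\kappa\le1$, put

$$\mathcal D_\kappa\zeta=(\mathcal D\zeta,\kappa Z_1\zeta,\dots,\kappa Z_6\zeta).$$

Extend $\mathbb A$ by an identity block. Let $\mathcal P_\kappa$ be the operator in (3.10) with $\mathcal D_\kappa$ in place of $\mathcal D$. Let $\mathcal V$ be the completion of $C_c^\infty(\Omega)$ in the norm $\|\mathcal D_1\zeta\|$.

For $\zeta\in C^2([0,T];\mathcal V)$, testing with $\zeta_t$ gives

$$
\|(\zeta_t,\mathcal D_\kappa\zeta)(t)\|\le C\|(\zeta_t,\mathcal D_\kappa\zeta)(0)\|+C\int_0^t\|\mathcal P_\kappa\zeta\|, \tag{4.1}
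$$

uniformly in $\kappa$.

We have $\mathcal A^1\subset C^\infty([0,T];\mathcal V)$. Indeed, cutting off an element of $\mathcal A^1$ at $w\sim\varepsilon$ produces an error of squared norm $O(\int_0^{2\varepsilon}w^{\alpha-1}dw)$, which tends to zero. So (4.1) with $\kappa=0$ proves the uniqueness assertion.

For $\kappa>0$ the spatial form is coercive on $\mathcal V$. Galerkin's method shows that

$$\mathcal P_\kappa:C^\infty_\flat([0,T];\mathcal V)\to C^\infty_\flat([0,T];\mathcal V')$$

is an isomorphism. For the estimates, differentiate the Galerkin system $k$ times in $t$ and test with $\partial_t^{k+1}\zeta$. Then integrate by parts in time in the terms containing $f$ or a derivative of $\mathbb A$. In Steps 2–4, $\kappa>0$ and $\zeta=\mathcal P_\kappa^{-1}f$.

**Step 2: commutators.** For a spatial field $Z=Z_j$, the functions $\delta Z$ and $\mu_Z=Zw/w$ are smooth on $\overline\Omega$. Define

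$$\hat Z\zeta=[Z,\zeta]+(\delta Z)\zeta,\qquad \check Z=-\hat Z^*,$$

and let $\hat Z_0=\check Z_0=\partial_t$. Both $\hat Z$ and $\check Z$ equal $Z$ plus a smooth matrix. Direct calculation gives

$$
\begin{aligned}
\delta\hat Z\zeta&=(Z+\delta Z)\,\delta\zeta,\\
(\hat Z\zeta)\cdot\nabla w&=(Z+\delta Z-\mu_Z)(\zeta\cdot\nabla w)-w\,\zeta\cdot\nabla\mu_Z .
\end{aligned}\tag{4.2}
$$

Let $\mathrm{Op}^k$ denote any operator $\sum_{|I|\le k}c_IZ^I$ whose matrix coefficients are independent of $t$ and $U$, and are bounded in $\mathcal A^0$ uniformly in $\kappa$. The commutators of $\hat Z$ with $X$ and with $\kappa Z_j$ are of class $\mathrm{Op}^1$. Together with (4.2), this gives

$$\mathcal D_\kappa\hat Z=(Z+\mathrm{Op}^0)\mathcal D_\kappa+\mathrm{Op}^1.$$

Taking adjoints and iterating, we obtain for $|I|=s\ge1$

$$
\begin{aligned}
\mathcal D_\kappa\hat Z^I&=(Z^I+\mathrm{Op}^{s-1})\mathcal D_\kappa+\mathrm{Op}^s,\\
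\check Z^I\mathcal D_\kappa^*&=\mathcal D_\kappa^*(Z^I+\mathrm{Op}^{s-1})+\mathrm{Op}^s .
\end{aligned}\tag{4.3}
$$

**Step 3: regularity for fixed $\kappa>0$.** Let $\varphi_\varepsilon$ be the flow of a spatial field $Z$. The operator $\hat Z$ generates the group

$$T_\varepsilon\zeta=j_\varepsilon(D\varphi_\varepsilon)^{-1}\zeta\circ\varphi_\varepsilon,\qquad j_\varepsilon=(w\circ\varphi_\varepsilon/w)^\alpha\det D\varphi_\varepsilon,$$

and $\delta T_\varepsilon\zeta=j_\varepsilon(\delta\zeta)\circ\varphi_\varepsilon$. The ratio $w\circ\varphi_\varepsilon/w$ is smooth and positive, and $\varphi_\varepsilon$ preserves the class of tangent fields. Since $\mathcal D_\kappa$ contains all of $Z_1,\dots,Z_6$, it follows that

$$\mathcal D_\kappa T_\varepsilon\zeta=(M_\varepsilon\mathcal D_\kappa\zeta)\circ\varphi_\varepsilon,$$

with matrices $M_\varepsilon\in\mathcal A^0$ that depend smoothly on $\varepsilon$.

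A change of variables now shows that $T_{-\varepsilon}^*\mathcal P_\kappa T_{-\varepsilon}$ has the same form as $\mathcal P_\kappa$. Its coefficients, and the source $T_{-\varepsilon}^*f$, are smooth in $\varepsilon$ with values in $C^\infty([0,T];L^\infty)$, because $\mathbf a,f\in\mathcal A^0$. By Step 1 and the resolvent identity, the corresponding solution $T_\varepsilon\zeta$ is smooth in $\varepsilon$ with values in $C_\flat^\infty([0,T];\mathcal V)$.

The same argument applies to finite products of such groups. Differentiating at $\varepsilon=0$ gives

$$\zeta_I:=\hat Z^I\zeta\in C_\flat^\infty([0,T];\mathcal V)\quad\text{for every }I.$$

This justifies the next calculation.

**Step 4: estimates uniform in $\kappa$.** Put

$$\mathbf u=(\zeta_t,\mathcal D_\kappa\zeta),\qquad \|\mathbf u\|_{s,t}^2=\sum_{|I|\le s}\int_0^t\|Z^I\mathbf u\|^2 .$$

Apply $\check Z^I$, with $|I|=s\ge1$, to the equation. By (4.3),

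$$g\,\partial_t^2\zeta_I+\mathcal D_\kappa^*\mathbb A\mathcal D_\kappa\zeta_I=f_I+\mathcal D_\kappa^*H_I,$$

where

$$
\begin{aligned}
f_I&=\check Z^I(f-g_1\zeta_t-g_0\zeta)+(g\hat Z^I-\check Z^Ig)\zeta_{tt}+\mathrm{Op}^s(\mathbb A\mathcal D_\kappa\zeta),\\
H_I&=[\mathbb A,Z^I]\mathcal D_\kappa\zeta+\mathbb A\,\mathrm{Op}^{s-1}\mathcal D_\kappa\zeta+\mathrm{Op}^{s-1}(\mathbb A\mathcal D_\kappa\zeta)+\mathbb A\,\mathrm{Op}^s\zeta .
\end{aligned}
$$

The operator $g\hat Z^I-\check Z^Ig$ has order $s-1$, and $\mathbf u$ contains both $\zeta$ and $\zeta_t$. Hence $f_I-\check Z^If$ and $\partial_tH_I$ are sums of bounded multiples of terms

$$(Z^{I_1}\mathbf a)(Z^{I_2}\mathbf u),\qquad |I_1|+|I_2|\le s+1,\quad |I_2|\le s .$$

By interpolation, the norm of such a term in $L^2(0,t;\mathcal H)$ is at most

$$C_s\big(|\mathbf a|_1\|\mathbf u\|_{s,t}+|\mathbf a|_{s+1}\|\mathbf u\|_{0,t}\big).$$

Here we use that $\|\mathbf u\|_{s,t}$ is an ordinary Sobolev norm of $w^{(\alpha+1)/2}\mathbf u$ in the variables $(t,\sigma,\log w)$. The constant is independent of $t$, because $\mathbf u$ extends by zero to negative times.

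Test the equation with $\partial_t\zeta_I$, and integrate the $H_I$ term by parts in time. Since $H_I(0)=0$, Gronwall's lemma gives

$$\|(\partial_t\zeta_I,\mathcal D_\kappa\zeta_I)(t)\|^2\le C\int_0^t\big(\|f_I\|^2+\|\partial_tH_I\|^2\big).$$

For the empty word use (4.1). By (4.3) and induction on $s$, the left sides for $|I|\le s$ control $\sum_{|I|\le s}\|Z^I\mathbf u(t)\|^2$. The terms $\mathrm{Op}^s\zeta$ are controlled because $\zeta_I$ is the first entry of $\mathcal D_\kappa\zeta_I$. Therefore

$$\frac{d}{dt}\|\mathbf u\|_{s,t}^2\le C_s\big(\|\mathbf u\|_{s,t}^2+|f|_s^2+|\mathbf a|_{s+1}^2\|\mathbf u\|_{0,T}^2\big).$$

Together with (4.1), this yields

$$
\|\mathbf u\|_{s,T}\le C_s\big(|f|_s+|\mathbf a|_{s+1}|f|_0\big). \tag{4.4}
$$

The constant is independent of $\kappa$. It depends on $\mathbf a$ only through $|\mathbf a|_1$ and the lower bounds for $g$ and $\mathbb A$.

**Step 5: the limit.** Estimate (4.4) at order $s+1$ bounds $\zeta_I$ in $L^2(0,T;\mathcal V)$ for $|I|\le s$, uniformly in $\kappa$. A weak limit as $\kappa\to0$ is a flat solution of (3.10) with the same bounds.

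In a collar chart,

$$\delta\zeta=w^{-\alpha}\partial_w(w^\alpha\zeta\cdot\nabla w)+\mathrm{Op}^1\zeta,$$

where the last term has no time derivative. For $\psi$ vanishing near $w=0$, Hardy's inequality states that

$$\int_0^{w_0}w^{-1-\alpha}\psi^2\,dw\le\frac4{\alpha^2}\int_0^{w_0}w^{1-\alpha}(\partial_w\psi)^2\,dw .$$

Taking $\psi=w^\alpha\zeta\cdot\nabla w$ and using density, we get $\|w^{-1/2}\zeta\cdot\nabla w\|\le C\|\zeta\|_{\mathcal V}$ on $\mathcal V$.

Apply this to each $\zeta_I$ and use (4.2). All conormal derivatives of $\zeta$ and of

$$\sqrt w\operatorname{div}\zeta=\sqrt w\,\delta\zeta-\alpha w^{-1/2}\zeta\cdot\nabla w$$

are then tamely bounded in $L^2(0,T;\mathcal H)$. Sobolev embedding in the variables $(t,\sigma,\log w)$ puts both functions in $\mathcal A^{-(\alpha+1)/2}$. Hence $\zeta,\operatorname{div}\zeta\in\mathcal A^{\nu_0}$. ∎

## 5. Normal regularity: proof of Proposition 6

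Injectivity follows from Lemma 8 and (3.5). Lemma 8 also gives a flat solution of (3.4)–(3.5) with $\xi,R,d\in\mathcal A^{\nu_0}$. We show, with tame estimates, that for $\nu_0\le\nu\le1$,

$$
\xi,R,d\in\mathcal A^\nu\quad\Longrightarrow\quad \xi,R\in\mathcal A^{\nu^+},\quad d\in\mathcal A^{\min(\nu^+,1)}. \tag{5.1}
$$

Finitely many applications then give $\xi,R\in\mathcal A^2_\flat$. It suffices to work in a collar chart. By (1.3),

$$
X^*\dot b\in w\mathcal A^\nu\subset\mathcal A^{\nu^+}. \tag{5.2}
$$

*The normal component.* Since $F\in\mathcal A^1$, we have $\zeta\in\mathcal A^\nu$. The identity $\operatorname{div}\zeta=Jd$ gives $\partial_w(\zeta\cdot\nabla w)\in\mathcal A^\nu$. By Lemma 4(2), $\zeta\cdot\nabla w\in\mathcal A^{\nu^+}$. Consequently

$$\psi:=G\cdot\xi=(\alpha+1)Q\,\zeta\cdot\nabla w+w\,\zeta\cdot\nabla Q\in\mathcal A^{\nu^+}.$$

*The full displacement.* Varying the first identity in (3.2) gives

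$$\dot G\cdot\partial_a\eta=\partial_aG\cdot\xi-\partial_a\psi+wJ(d\,\partial_aQ+\partial_aR).$$

The last two terms lie in $\mathcal A^{\nu^+}$. Take the scalar product of (3.4) with $\partial_a\eta$ and use (5.2). Also differentiate $\psi$ twice in time. We obtain

$$
\begin{aligned}
\partial_a\eta\cdot\xi_{tt}+\partial_aG\cdot\xi&\in\mathcal A^{\nu^+}\qquad(a=1,2),\\
G\cdot\xi_{tt}+2G_t\cdot\xi_t+G_{tt}\cdot\xi&\in\mathcal A^{\nu^+}.
\end{aligned}\tag{5.3}
$$

By (3.3), this is a nondegenerate system of ordinary differential equations in $t$, with coefficients in $\mathcal A^2$. Lemma 4(4) gives $\xi\in\mathcal A^{\nu^+}$.

*The pressure.* By (3.1),

$$\dot G=N\Lambda R+\sum_awN^a\partial_aR+\dot N\Lambda Q+\sum_aw\dot N^a\partial_aQ .$$

The second term lies in $w\mathcal A^\nu$. The last two terms contain only conormal derivatives of $\xi$, with coefficients in $\mathcal A^2$, so they lie in $\mathcal A^{\nu^+}$. Thus (3.4) gives $N\Lambda R\in\mathcal A^{\nu^+}$. Since $N\in\mathcal A^2$ and $|N|$ is bounded below, Lemma 4(3) gives $R\in\mathcal A^{\nu^+}$.

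*The divergence.* The coefficients in the last expression of (3.5), and $f_2$, lie in $\mathcal A^1$. Solving for $d$ gives $d\in\mathcal A^{\min(\nu^+,1)}$.

Each operation used is tame, and the number of iterations depends only on $\alpha$. This proves (5.1) and Proposition 6. ∎

## 6. Proof of Theorem 1

**Lemma 9.** *An admissible solution $U\in\mathcal A^2\times\mathcal A^2$ of (1.4) is smooth on $[0,T]\times\overline\Omega$. Its $C^k$ norms are bounded uniformly when $U$ and $u_0$ range over bounded sets of $\mathcal A^2$ and $C^\infty$, with $J$ and $P$ bounded below.*

*Proof.* Suppose that $U\in\mathcal A^m$ with $m\ge2$. In the relation

$$Q=KJ^{-\gamma}+\tfrac12w^{2\theta-1}|Y\eta|^2J^{-2},$$

the right side has strictly negative derivative in $J$. So $J$ is a smooth function of $K$, $Q$ and $w^{2\theta-1}|Y\eta|^2$, and hence $J\in\mathcal A^m$. By (1.3), $X^*b\in\mathcal A^{m+1}$.

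In a collar chart put $\xi=\partial_w\eta$. By (3.2), $\psi:=G\cdot\xi=J\Lambda Q\in\mathcal A^m$. Differentiate (1.4) and the first identity of (3.2) in $w$:

$$\xi_{tt}+\partial_wG\in\mathcal A^m,\qquad \partial_wG\cdot\partial_a\eta=\partial_aG\cdot\xi-\partial_a\psi+\partial_w(wJ\partial_aQ).$$

Thus $\xi$ satisfies the system (5.3), now with coefficients and right sides in $\mathcal A^m$. Its Cauchy data are smooth. Lemma 4(4) gives $\xi\in\mathcal A^m$, so $\eta\in\mathcal A^{m+1}$.

Finally,

$$N\Lambda Q=-\eta_{tt}-X^*b-\sum_awN^a\partial_aQ\in\mathcal A^{m+1},$$

so $Q\in\mathcal A^{m+1}$ by Lemma 4(3). Every step preserves boundedness, and induction on $m$ finishes the proof. ∎

**Existence.** After eliminating $Q$, equation (1.4) takes the form

$$
\eta_{tt}=\mathcal F(y,D\eta,D^2\eta). \tag{6.1}
$$

The function $\mathcal F$ is smooth for $y\in\overline\Omega$ and $J>0$, by (1.3) and because $2\theta$ is a positive integer. So the equation determines all the derivatives $\partial_t^k\eta(0)\in C^\infty(\overline\Omega)$, continuously in $u_0$.

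By Borel's lemma, choose a smooth $\eta_*$ with this Taylor series. Define $Q_*$ by the second equation of (1.4). For small $T$, the pair $U_*=(\eta_*,Q_*)$ is admissible, and $\Phi(U_*)$ is flat.

For $V\in C^\infty([0,T]\times\overline\Omega)$ near $U_*$ and $W\in\mathcal A_\flat^2\times\mathcal A_\flat^2$ near $0$, put

$$\Psi(V,W)=\big(V,\ \Phi(V+W)-\Phi(V)\big).$$

The second component lies in $\mathcal A^2_\flat\times\mathcal A^1_\flat$. The derivative of $\Psi$ is triangular, and it has a tame inverse by Proposition 6. By Lemma 5 and the Nash–Moser theorem, $\Psi$ has a continuous inverse on an open neighborhood of $(U_*,0)$.

Let $\chi$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_\tau(t)=\chi(t/\tau)$. By flatness, $\chi_\tau\Phi(U_*)\to0$ in $C^\infty$ as $\tau\to0$. For a fixed small $\tau$ we may therefore solve

$$\Psi(U_*,W)=(U_*,-\chi_\tau\Phi(U_*)).$$

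Then $U=U_*+W$ solves (1.4) on $[0,\tau]$. It is smooth by Lemma 9.

Now let $u_0^n\to u_0$. The map that sends a smooth function to its Taylor series at $t=0$ is a continuous surjection of Fréchet spaces, hence open. So the approximate solutions can be chosen with $U_*^n\to U_*$. For large $n$ the construction works with the same $\tau$, and it gives solutions $U^n\to U$ in $\mathcal A^2$. By Lemma 9 they are bounded in every $C^k$. From now on we write $T$ for $\tau$.

**Uniqueness and stability.** We first record an interpolation inequality. For small $r$, every point of $\overline\Omega$ is within distance $Cr$ of a ball of radius $r$ on which $w\ge cr$. Taylor's formula and the equivalence of norms on polynomials give, for $l>k$,

$$
\|f\|_{C^k}\le C\big(r^{-k-(\alpha+3)/2}\|f\|+r^{l-k}\|f\|_{C^l}\big). \tag{6.2}
$$

Optimizing in $r$ shows that $\|f\|_{C^2}^2\le C\|f\|\,\|f\|_{C^l}$ when $l$ is large.

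Let $\tilde\eta$ be a smooth solution with initial velocity $\tilde u_0$, and put $\xi=\tilde\eta-\eta$. The operator $-L$ at $U$ is the linearization of $\mathcal F$ at $\eta$. Therefore

$$
\xi_{tt}+L\xi=\mathcal R,\qquad \|\mathcal R(t)\|_{L^\infty}\le C\|\xi(t)\|_{C^2}^2 . \tag{6.3}
$$

Hence $\|\mathcal R(t)\|\le C\|\xi(t)\|$, with $C$ depending on the $C^l$ norms of the two solutions and on lower bounds for their Jacobians. Estimate (4.1) and Gronwall's lemma give

$$\sup_{t\le T}\|\xi(t)\|\le C\|\tilde u_0-u_0\| .$$

This proves uniqueness. For $\tilde\eta=\eta^n$ the constant is independent of $n$. Interpolating with the uniform high-order bounds, by (6.2) in space and the usual inequality in time, gives (W2). ∎

## 7. Proof of Theorem 2

Let $y_*\in\Gamma$ be the given point, and let $L$ be the linearized operator at $\eta$. We construct approximate solutions concentrated at depth $h^2$ that decay on the time scale $h$. By duality, they force nearby solutions to separate.

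**Lemma 10.** *For each $n$ and all sufficiently small $h>0$, there is a real smooth vector field $\phi$, supported in $[0,T]\times\mathcal K_h$ with $\mathcal K_h\Subset\Omega$, such that*

$$
\begin{gathered}
|\phi|\le C_n,\qquad |\phi_{tt}+L\phi|\le C_nh^n,\qquad (|\phi|+|\phi_t|)\big|_{t=\sqrt h}\le C_nh^n,\\
\|\phi(0)\|^2\ge c\int_{\mathcal K_h}w^\alpha dy>0,\qquad \|\phi(0)\|_{C^k}\le C_{n,k}h^{-3k}.
\end{gathered}
$$

*Proof.* **Step 1: a mixed system.** Put $\mathcal D'\zeta=(\zeta,X\zeta,w^{-1/2}\zeta\cdot\nabla w)$. By (3.7), $J\mathfrak q$ is a quadratic form in $\sqrt w\operatorname{div}\zeta$ and $\mathcal D'\zeta$. Its coefficients are smooth functions of $(t,y,\sqrt w)$. The coefficient of $(\sqrt w\operatorname{div}\zeta)^2$ is

$$c_0=J^{-1}(\gamma P+|b|^2/w)>0 .$$

Completing the square gives a linear form $\ell$ and a symmetric matrix $\mathbb A'$ such that

$$S^TLS=\mathcal E^*c_0\mathcal E+\mathcal D'^*\mathbb A'\mathcal D',\qquad \mathcal E\zeta=\sqrt w\operatorname{div}\zeta+\ell(\mathcal D'\zeta).$$

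So $\phi=S\zeta$ solves $\phi_{tt}+L\phi=0$ if, for some scalar $\pi$,

$$
S^T(S\zeta)_{tt}+\mathcal D'^*\mathbb A'\mathcal D'\zeta+\mathcal E^*\pi=0,\qquad \mathcal E\zeta-\pi/c_0=0. \tag{7.1}
$$

**Step 2: scaling.** The field $Y$ is tangent to $\Gamma$ and nonzero at $y_*$. Choose coordinates $z$ centered at $y_*$ in which

$$\Omega=\{z_3>0\},\qquad Y=\partial_{z_1},\qquad w=z_3(1+O(|z|)).$$

We use the components of $\zeta$ in these coordinates, and read the first equation of (7.1) as an equation for covectors. Set

$$t=hs,\qquad z=(hr_1,hr_2,h^2r_3),\qquad (\zeta,\pi)=e^{i(\mu z_1/h^2+z_2/h^3)}(a,\varpi)(s,r).$$

Here $r$ ranges over a small closed ball $\mathcal K$ centered at $(0,0,1)$, and $\mu>0$ will be chosen below. Let $\mathcal K_h$ be the corresponding subset of $\Omega$.

On amplitudes, the operators $h^2\partial_{z_1}$, $h^2\partial_{z_2}$, $h^2\partial_{z_3}$ act as

$$i\mu+h\partial_{r_1},\qquad ih^{-1}+h\partial_{r_2},\qquad \partial_{r_3}.$$

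Also $\sqrt w=h\sqrt{r_3}\,(1+O(h))$. The operator $\mathcal D'$ differentiates only in $z_1$. Therefore, up to terms of order $h$,

$$h\mathcal D'\zeta\sim(0,\ i\mu\sqrt{r_3}\,a,\ a^3/\sqrt{r_3}),\qquad h^2\mathcal E\zeta\sim i\sqrt{r_3}\,a^2,\qquad h^2\mathcal E^*\pi\sim-i\sqrt{r_3}\,\varpi\,dz_2 .$$

Multiply both equations in (7.1) by $h^2$ and expand the coefficients by Taylor's formula. This gives an expansion $\sum_{j\ge0}h^j\mathcal L_j$. Each $\mathcal L_j$ is a differential operator in $(s,r)$ of order at most two, with coefficients polynomial in $s$ and smooth in $r$. The remainder after order $l$ has coefficients $O(h^{l+1}(1+s)^{l+1})$, together with their derivatives, for $0\le s\le T/h$.

The leading operator is

$$\mathcal L_0(a,\varpi)=\big(\bar g\,a_{ss}+M(r_3)a-i\sqrt{r_3}\,\varpi\,dz_2,\ \ i\sqrt{r_3}\,a^2\big).$$

Here $\bar g$ is the Euclidean metric at $y_*$ in the coordinates $z$, and $M(r_3)$ is Hermitian. Since $\mathbb A'$ was obtained by completing the square in (3.7), the Hermitian form of $M(1)$ is

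$$
\min_{\mathsf d\in\mathbb C}\Big\{\gamma K|\mathsf d|^2+2(\alpha+1)Q\operatorname{Re}(\mathsf d\,\overline{a^3})+\alpha(\alpha+1)Q|a^3|^2+|i\mu a-\mathsf d\,\partial_{z_1}|_{\bar g}^2\Big\}, \tag{7.2}
$$

with $K$ and $Q$ evaluated at $t=0$, $y=y_*$.

**Step 3: the unstable direction.** The form (7.2) is positive at $a=(1,0,0)$. Now take

$$\mathsf d=-\frac{(\alpha+1)Q}{\gamma K},\qquad a=\Big(\frac{\mathsf d}{i\mu},0,1\Big).$$

The expression in braces equals

$$\frac{\alpha(\alpha+1)Q}{\gamma K}\,\mathcal N_0(y_*)+\mu^2\bar g_{33}.$$

Fix $\mu$ so small that this is negative.

Let $\bar g'$ and $M'$ be the $2\times2$ blocks of $\bar g$ and $M$ with indices $1,3$. After shrinking $\mathcal K$, the matrix $(\bar g')^{-1}M'(r_3)$ has eigenvalues $-\lambda(r_3)^2<0<\omega(r_3)^2$, with $\lambda,\omega>0$. These eigenvalues are simple, so they and suitable eigenvectors are smooth in $r_3$.

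**Step 4: solving to any order.** Let $\mathcal S$ be the space of smooth functions of $s\ge0$ and $r$, supported in $r\in\mathcal K$, all of whose derivatives decay faster than any power of $s$. Every $\mathcal L_j$ preserves $\mathcal S^4$.

We claim that $\mathcal L_0$ maps $\mathcal S^4$ onto itself. Its last equation determines $a^2$. After diagonalization, components $1$ and $3$ of the first equation become

$$f_{ss}-\lambda^2f=k_-,\qquad f_{ss}+\omega^2f=k_+,\qquad k_\pm\in\mathcal S .$$

These have the respective solutions

$$-\frac1{2\lambda}\int_0^\infty e^{-\lambda|s-s'|}k_-(s')\,ds',\qquad \int_s^\infty\frac{\sin\omega(s'-s)}{\omega}\,k_+(s')\,ds',$$

both of which lie in $\mathcal S$. Component $2$ then determines $\varpi$. This proves the claim.

In the same way we obtain $(a_0,\varpi_0)\in\mathcal S^4$ in the kernel of $\mathcal L_0$. Take $a_0^2=0$ and

$$(a_0^1,a_0^3)=\chi(r)\,e^{-\lambda(r_3)s}\,e_-(r_3),$$

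where $e_-$ is an eigenvector for $-\lambda^2$ and $\chi\not\equiv0$ is a smooth function supported in $\mathcal K$. Then solve successively

$$\mathcal L_0(a_j,\varpi_j)=-\sum_{i=1}^j\mathcal L_i(a_{j-i},\varpi_{j-i}),\qquad 1\le j\le n+3,$$

and put $(a,\varpi)=\sum_jh^j(a_j,\varpi_j)$.

The residuals in (7.1) have amplitudes $O(h^{n+2})$, together with their $(s,r)$ derivatives. Eliminating $\pi$ applies $\mathcal E^*$ to one residual, at the cost of a factor $h^{-2}$. So $\phi=S\zeta$ satisfies $\phi_{tt}+L\phi=O(h^n)$.

The bound at $t=\sqrt h$ follows from rapid decay at $s=h^{-1/2}$. The other bounds follow from the form of the ansatz and from $a_0(0,\cdot)\not\equiv0$. Finally, replace $\phi$ by its real or imaginary part, whichever has the larger norm at $t=0$. ∎

*Proof of Theorem 2.* Fix $n$, take $\phi$ from Lemma 10, and put $v=h^n\phi(0)$. Let $\tilde\eta$ be a $C^2$ solution on $[0,\sqrt h]$ with initial velocity $u_0+v$. Put

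$$\xi=\tilde\eta-\eta,\qquad m=\|\xi\|_{C^2([0,\sqrt h]\times\overline\Omega)},$$

and suppose that $m\le h^{n/2+1}$. For small $h$, (6.3) then holds with a constant that depends only on $\eta$ and the fixed data.

Since $L$ is formally symmetric and $\phi$ has compact support in $\Omega$,

$$\frac d{dt}\big(\langle\xi_t,\phi\rangle-\langle\xi,\phi_t\rangle\big)=\langle\mathcal R,\phi\rangle-\langle\xi,\phi_{tt}+L\phi\rangle .$$

Integrate over $[0,\sqrt h]$, using $\xi(0)=0$ and $\xi_t(0)=v$, and divide by $\int_{\mathcal K_h}w^\alpha dy$. Lemma 10 gives

$$h^n\le C_n(m^2+mh^n)\le C_n(h^{n+2}+h^{3n/2+1}).$$

This is false for small $h$. Hence $m>h^{n/2+1}$ whenever $h$ is small enough, depending on $n$.

Choose such a value $h=h_n\le1/n$, small enough also that the corresponding field $v_n$ satisfies

$$\|v_n\|_{C^k}\le h_n^{\,n-3k-1}\qquad\text{for all }k\le n .$$

Set $T_n=\sqrt{h_n}$ and $m_n=h_n^{n/2+1}$. Then $v_n\to0$ in $C^\infty(\overline\Omega)$. For fixed $k$ and $\vartheta>\frac12$,

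$$\frac{m_n}{\|v_n\|_{C^k}^\vartheta}\ge h_n^{\,n(1/2-\vartheta)+1+\vartheta(3k+1)}\longrightarrow\infty .\qquad∎$$

## References

1. I. B. Bernstein, E. A. Frieman, M. D. Kruskal, R. M. Kulsrud, *An energy principle for hydromagnetic stability problems*, Proc. Roy. Soc. London A 244 (1958).
2. D. Coutand, S. Shkoller, *Well-posedness in smooth function spaces for the moving-boundary three-dimensional compressible Euler equations in physical vacuum*, Arch. Ration. Mech. Anal. 206 (2012).
3. X. Gu, C. Luo, J. Zhang, *Local well-posedness of the free-boundary incompressible magnetohydrodynamics with surface tension*, arXiv preprint, May 2021.
4. X. Gu, Y. Wang, *On the construction of solutions to the free-surface incompressible ideal magnetohydrodynamic equations*, J. Math. Pures Appl. 128 (2019).
5. R. S. Hamilton, *The inverse function theorem of Nash and Moser*, Bull. Amer. Math. Soc. 7 (1982).
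6. M. Ifrim, D. Tataru, *The compressible Euler equations in a physical vacuum: a comprehensive Eulerian approach*, Ann. Inst. H. Poincaré C 41 (2024).
7. J. Jang, N. Masmoudi, *Well-posedness of compressible Euler equations in a physical vacuum*, Comm. Pure Appl. Math. 68 (2015).
8. N. Lerner, T. Nguyen, B. Texier, *The onset of instability in first-order systems*, J. Eur. Math. Soc. 20 (2018).
9. H. Lindblad, *Well-posedness for the linearized motion of an incompressible liquid with free surface boundary*, Comm. Pure Appl. Math. 56 (2003).
10. H. Lindblad, J. Zhang, *Anisotropic regularity of the free-boundary problem in compressible ideal magnetohydrodynamics*, Arch. Ration. Mech. Anal. 247 (2023); arXiv:2106.12173.
11. S. Liu, T. Luo, *Physical vacuum problems for the full compressible Euler equations: low-regularity Hadamard-style local well-posedness*, arXiv:2411.17153.
12. T. Makino, *On spherically symmetric motions of a gaseous star governed by the Euler–Poisson equations*, Osaka J. Math. 52 (2015).
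13. W. A. Newcomb, *Convective instability induced by gravity in a plasma with a frozen-in magnetic field*, Phys. Fluids 4 (1961).
14. E. N. Parker, *The dynamical state of the interstellar gas and field*, Astrophys. J. 145 (1966).
15. P. Secchi, Y. Trakhinin, *Well-posedness of the plasma–vacuum interface problem*, Nonlinearity 27 (2014); arXiv:1301.5238.
16. P. Secchi, Y. Trakhinin, T. Wang, *Stability and existence of relativistic plasma–vacuum interfaces*, arXiv:2604.26864.
17. Y. Trakhinin, T. Wang, *Well-posedness of free boundary problem in non-relativistic and relativistic ideal compressible magnetohydrodynamics*, Arch. Ration. Mech. Anal. 239 (2021); arXiv:1912.11924.
18. Y. Trakhinin, T. Wang, *Well-posedness for the free-boundary ideal compressible magnetohydrodynamic equations with surface tension*, Math. Ann. 383 (2022); arXiv:2104.03659.
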